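\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[letterpaper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
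\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Existence of isolated creases at the critical compression for compressible neo-Hookean half-planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A soft elastic half-plane compressed parallel to its free surface folds before it wrinkles. Computations of Hohlfeld and Mahadevan \cite{HM} indicate that at one critical compression the flat state shares the minimum of the energy with a scale-free family of isolated folds, called creases. We prove that such minimizers exist for a class of compressible neo-Hookean materials with bounded volumetric energy, interpenetration of matter being forbidden. The critical compression is the one at which quasiconvexity at the boundary is lost. The minimizers are obtained by blowing up periodic ones, and they cannot be $C^1$ bi-Lipschitz embeddings. The main difficulty is to exclude arrays of many small creases. This is done by a second variation that uses the M\"obius covariance of elastic boundary layers with one-sided spectrum.
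\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the elastic energy of deformations $y:\Omega\to\R^2$ of the half-plane $\Omega=\{x=(x_1,x_2):x_2>0\}$, whose boundary is a free surface. The energy density is of compressible neo-Hookean type:
\begin{align}\label{W}
W(\nabla y)=\tfrac12|\nabla y|^2+h(\det\nabla y).
\end{align}
The surface may touch itself, but matter may not interpenetrate. At infinity the body is compressed uniformly in the $x_1$ direction.

Biot \cite{Biot} computed the compression at which the flat state becomes linearly unstable. In experiments, sharp folds appear well before that point \cite{GC}. Hohlfeld and Mahadevan \cite{Ho,HM} proposed the following explanation, supported by simulations of incompressible rubber. There is a smaller critical compression at which the half-plane has, besides the flat state, a family of localized energy minimizers, related to one another by translations and dilations. As the load decreases to this value, a fold shrinks to a point while keeping the shape of one of these minimizers. We establish the existence of the minimizers, and their role as blow-up limits, for the materials described in Assumption \ref{ass}. To our knowledge this is the first existence proof for the critical crease in any hyperelastic model.

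\subsection{The variational problem and its normalization}

\subsubsection{Deformations near the flat state at infinity}

Let $p=-h'$ be the pressure.

\begin{ass}\label{ass}
The function $p$ is smooth on $[0,\infty)$, with $p>0$, $p'<0$, $p(1)=1$ and $p(0)\geq4$. The function $\gamma(J)=-Jp'(J)/p(J)$ is nondecreasing and has a limit in $(1,\infty)$ as $J\to\infty$.
\end{ass}

It follows that $h$, $(1+J)h'$ and $(1+J)^2h''$ are bounded.

\begin{exam}[Blatz--Ko rubber]
Take $p(J)=\big((1+\delta)/(J+\delta)\big)^{\gamma_\infty}$ with $\gamma_\infty>1$ and $0<\delta\leq1/3$. For $\delta=0$ this would be the rubber law of Blatz and Ko \cite{BK}. The shift $\delta$, which may be arbitrarily small, makes the cost of total compression finite. The Poisson ratio is $\frac12(1-1/\gamma(1))$, so it can be arbitrarily close to $\frac12$.
\end{exam}

The homogeneous compressed states with traction-free surface are $y=F_\mu x$, where
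\begin{align}
F_\mu=\diag\Big(\sqrt{\mu J_\mu},\sqrt{J_\mu/\mu}\Big),\qquad p(J_\mu)=1/\mu,\qquad 1/p(0)<\mu\leq1.
\end{align}
Thus $\mu$ is the ratio of the two stretches, and the compression increases as $\mu$ decreases. To make the class of competitors independent of $\mu$, we write $y(x)=F_\mu^{1/2}z(F_\mu^{1/2}x)$. Throughout the paper,
\begin{align}
z=x+v,\qquad H=\nabla v,\qquad Z=I+H,\qquad j=\det Z.
\end{align}
The energy density relative to the loaded flat state, $W(\nabla y)-W(F_\mu)-W'(F_\mu):(\nabla y-F_\mu)$, is $J_\mu/\mu$ times
\begin{align}\label{cW}
\cW_\mu(Z)=\tfrac12q_\mu(H)+\tr H+h_\mu(j)=\tfrac12q_\mu(H)-\det H+h^\circ_\mu(j).
\end{align}
Here
\begin{align*}
q_\mu(H)=\mu^2H_{11}^2+\mu(H_{12}^2+H_{21}^2)+H_{22}^2,\qquad h_\mu(j)=\frac{h(J_\mu j)-h(J_\mu)}{J_\mu\,p(J_\mu)},
\end{align*}
and $h_\mu^\circ(j)=h_\mu(j)+j-1$ is convex and nonnegative. We set $\Gamma=h_\mu''(1)=\gamma(J_\mu)$, and we often omit the subscript $\mu$ from $q$, $\cW$ and the functionals below.

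\begin{defn}
A map $z\in H^1_{loc}(\overline\Omega;\R^2)$ is \emph{admissible} if $j\geq0$ almost everywhere and
\begin{align}\label{CN}
\int_\Omega\varphi(z)\,j\,dx\leq\int_{\R^2}\varphi\qquad\text{for all }0\leq\varphi\in C_c(\R^2).
\end{align}
We use three classes of admissible maps.

(i) $\cA$ consists of those that are continuous on $\overline\Omega$ and satisfy $H\in L^2(\Omega)$ and $v(x)=o(|x|)$ at infinity.

(ii) $\cA_0$ consists of the elements of $\cA$ for which $v$ has bounded support.

(iii) For $0<P<\infty$, $\cA_P$ consists of those for which $v$ has period $P$ in $x_1$ and $H\in L^2(\Omega_P)$, where $\Omega_P=(\R/P\Z)\times(0,\infty)$.

The energy $E_\mu(z)$ is the integral of $\cW_\mu(\nabla z)$ over $\Omega$ in cases (i) and (ii), and over $\Omega_P$ in case (iii). We call $z$ \emph{trivial} if $v$ is constant.
\end{defn}

Condition \eqref{CN} is the local form of the non-interpenetration condition of Ciarlet and Ne\v cas \cite{CN}. We also write $\cA_\infty=\cA$ and $\Omega_\infty=\Omega$.

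\subsubsection{The linear and nonlinear stability conditions}

Let $A=\cW''(I)$. The second variation at the flat state is
\begin{align}\label{a}
\ba_\mu(v,v)=\int AH:H=\int q_\mu(H)-2\det H+\Gamma(\tr H)^2,
\end{align}
and it is nondecreasing in $\mu$.

\begin{defn}
The \emph{Biot threshold} $\mu_B$ is the infimum of the $\mu$ for which there is $c>0$ with $\ba_\mu(v,v)\geq c\|\nabla v\|^2_{L^2(\Omega)}$ for all $v$.
\end{defn}

On $\cA_0$ the energy $E_\mu$ is a positive multiple of $\int(W(\nabla y)-W(F_\mu))$, because only the first diagonal entry of $W'(F_\mu)$ can be nonzero. So the inequality $E_\mu\geq0$ on $\cA_0$ is the condition of \emph{quasiconvexity at the boundary} of Ball and Marsden \cite{BM}, with non-interpenetrating competitors.

\subsubsection{Periodic minimizers and the main theorem}

\begin{theo}\label{main}
Under Assumption \ref{ass} there is $\mu_c\in(\mu_B,1)$ with the following properties.

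(i) For $\mu=\mu_c$ we have $E_\mu\geq0$ on $\cA$, and there exists a nontrivial $z\in\cA$ with $E_\mu(z)=0$.

(ii) For $\mu>\mu_c$ every nontrivial $z\in\cA$ has $E_\mu(z)>0$. For $\mu<\mu_c$ the energy is unbounded below on $\cA_0$.

(iii) For every $z$ as in (i), $v$ is bounded, and for large $x_2$ it is smooth with $|\nabla v|\leq Cx_2^{-2}$. No such $z$ is both bi-Lipschitz and of class $C^1(\overline\Omega)$.
\end{theo}

We call the minimizers in (i) \emph{creases}. If $z$ is a crease, then so are its horizontal translates and its dilates $\ell z(x/\ell)$. We obtain a crease from the following more precise statement.

\begin{theo}\label{main2}
For each $\mu$ the energy attains its minimum on $\cA_1$. The minimizers are trivial for $\mu\geq\mu_c$ and nontrivial for $\mu<\mu_c$. Let $\mu_n<\mu_c$ tend to $\mu_c$, let $z_n$ be corresponding minimizers, and put $\ell_n=\|\nabla v_n\|_{L^2(\Omega_1)}$. Then $\ell_n\to0$, and along a subsequence there are $a_n\in\D\Omega$ and $c_n\in\R^2$ such that
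\begin{align}
\ell_n^{-1}\big(v_n(a_n+\ell_nx)-c_n\big)\to v(x)
\end{align}
locally uniformly and strongly in $H^1_{loc}(\overline\Omega)$, where $x+v$ is a crease.
\end{theo}

\begin{rem}
The theorems do not cover exactly incompressible materials, for which the variations of Section \ref{secvar} are not admissible. Nor do they cover energies with $h(0+)=\infty$, for which the comparison map in Lemma \ref{epsreg} has infinite energy. Part (iii) shows that a crease is not a regular classical solution. It does not identify the irregularity with the self-contact seen in simulations. We make no claim of uniqueness.
\end{rem}

\subsection{Role of scale invariance and the loss of compactness}

\subsubsection{Wrinkles and creases}

The existing theory of creasing is mostly numerical or asymptotic. For incompressible neo-Hookean rubber, finite element computations \cite{HZS,HM} put the onset at a strain of about $35\%$, whereas Biot's strain is about $46\%$. The computations of \cite{PAEHT} indicate that creases do not arise through a local bifurcation. Ciarletta \cite{Ci} and Ciarletta and Truskinovsky \cite{CT} predict the onset by matching an assumed singular core to a linear far field. The link with quasiconvexity at the boundary was made in \cite{Ho,HM}, and it is studied for incompressible media in \cite{QCB}.

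The fact that nonlinear instability precedes linear instability is well understood. Cao and Hutchinson \cite{CH} attribute it to the coupling of surface modes, and folded trial fields exhibiting it appear in \cite{BiM,Fold}. We need this fact for our materials, and we derive it from the mode coupling in Proposition \ref{gap}. A trial field, however, only bounds the threshold. It gives no information on whether a nontrivial minimizer exists there, which is the question addressed here.

\subsubsection{Arrays of small creases}

Under dilation by $\ell$, both $E$ and $\int|H|^2$ are multiplied by $\ell^2$. Both are also nearly additive over widely separated pieces. So the strict subadditivity on which the concentration-compactness method \cite{Li} relies is absent. In particular, a sequence with $\int|H|^2=1$ and energy tending to zero could consist of $n$ folds, each of size $n^{-1/2}$. The strains in such a sequence remain of order one, so linear stability does not exclude it. Blowing up around one fold may give an infinite array, periodic or not, in place of a finite-energy solution. Most of the paper is devoted to showing that periodic minimizers do not behave in this way.

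\subsection{Use of conformal variations in the compactness argument}

Seen from a distance, a layer of small folds acts as a surface stress. A uniform surface stress exerts no force, whereas a modulated one lets the bulk relax. This is the mechanism behind stress domains on crystal surfaces \cite{AVMJ}. We modulate the layer by conjugating $z$ with a diffeomorphism that, along the surface, is a dilation by the factor $1+t\cos kx_1$. Here $k=2\pi/P$ is the lowest frequency allowed by the period. The relaxation of the bulk then lowers the second variation by an amount of order $k^2$.

The conjugation also distorts the far field of the layer. A direct estimate of this cost is of order $k^2\log P$, which is too large. However, the far field is essentially a linear boundary layer, a sum of decaying modes. On the boundary our variation is an infinitesimal M\"obius transformation of the circle, so it never moves a mode from positive to negative frequency or conversely. As a result there is an explicit corrector for which the cost of the linear far field is exactly zero (Lemma \ref{mobius}). Testing with all the M\"obius fields and summing is reminiscent of Hersch's eigenvalue argument \cite{He}. If the folds are small, what remains of the cost is $o(k^2)$, and minimality is contradicted.

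\section{Minimizers: formulation with periodic deformations}

Constants $C,c>0$ may change from line to line. They are independent of $P$ and locally uniform in $\mu$. We write $B_r$ for discs, and primes on $\cW$ denote derivatives in $Z$. Admissibility is preserved by each of the following operations:

(a) composition on the left with an orientation-preserving $C^1$ embedding;

(b) composition on the right with an orientation-preserving, locally bi-Lipschitz injection of $\Omega$ into itself;

(c) a change inside a disc $B\Subset\Omega$ that preserves the trace on $\D B$ and the condition $j\geq0$.

Here (c) holds because $\varphi(z)\det\nabla z$ is a null Lagrangian. In $\cA_P$, local changes are repeated periodically.

\subsection{The stress and the comparison of the classes}

Define the relative Kirchhoff stress $\Sigma$ and its nonlinear part $\tau$ by
\begin{align}
\Sigma=\cW'(Z)Z^T=AH+\tau.
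\end{align}
Taylor's formula for $|H|\leq1$, and Assumption \ref{ass} for $|H|\geq1$, give
\begin{align}\label{bounds}
|\cW|+|\tau|\leq C|H|^2,\qquad|\cW'|\leq C|H|,\qquad\cW\geq c|Z|^2-C\qquad\text{whenever }j\geq0.
\end{align}

\begin{lem}\label{algebra}
Let $r(j)=1+jh_\mu'(j)-(1-\Gamma)h_\mu(j)$ and $\bB=\diag(1+\Gamma,1-\Gamma)$. Then $0\leq r(j)\leq C|H|^2$, and
\begin{align}\label{mono}
\mu H_{11}^2+\tfrac12(H_{12}^2+H_{21}^2)\leq\D_\mu\cW_\mu\leq C|H|^2.
\end{align}
Moreover, for a constant $c_\mu$,
\begin{align}\label{virial}
\bB:\Sigma=2(1-\Gamma)\cW+2\Gamma(\mu^2H_{11}^2+\mu H_{12}^2)+2r(j)+c_\mu H_{11}.
\end{align}
\end{lem}

\begin{proof}
We have $r(1)=0$ and $r'(j)=-h_\mu'(j)\big(\gamma(J_\mu j)-\gamma(J_\mu)\big)$, so $(j-1)r'(j)\geq0$. Since $r$ is bounded, $0\leq r\leq C\min(1,|j-1|^2)\leq C|H|^2$. Differentiating the definition of $h_\mu$ gives $\D_\mu h_\mu=(\D_\mu\log J_\mu)\,r$, and $J_\mu$ is increasing. This proves \eqref{mono}. Identity \eqref{virial} follows from the first form of \eqref{cW} and
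\begin{align*}
\Sigma_{11}=(1+\mu^2H_{11})(1+H_{11})+\mu H_{12}^2+jh_\mu'(j),\qquad\Sigma_{22}=(1+H_{22})^2+\mu H_{21}^2+jh_\mu'(j).
\end{align*}
\end{proof}

We will use a theorem of M\"uller \cite{Mu}: if planar maps with nonnegative Jacobians converge weakly in $H^1_{loc}$, then their Jacobians converge weakly in $L^1$ on compact subsets of the interior. By exhaustion of the domain, it implies that admissibility passes to weak limits. It also implies that $\int h_\mu^\circ(j)$ is weakly lower semicontinuous, and so is $\int h_\mu(j)$ over bounded sets, also with bounded nonnegative weights.

\begin{prop}\label{exist}
For $P<\infty$ we have $E\geq c\|H\|_{L^2}^2-CP^2$ on $\cA_P$. If $z_n\in\cA_P$, $v_n\to v$ in $L^2_{loc}$ and $H_n\rightharpoonup H$ in $L^2(\Omega_P)$, then $z\in\cA_P$ and
\begin{align}\label{lsc}
\liminf E(z_n)\geq E(z)+c\liminf\|H_n-H\|^2_{L^2}.
\end{align}
In particular $E$ attains its minimum on $\cA_P$.
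\end{prop}

\begin{proof}
Let $\chi(x_2)$ equal $1$ on $[0,L]$, vanish beyond $2L$, and be affine in between. We use the two forms of \eqref{cW} with the weights $\chi$ and $1-\chi$, and integrate the determinant by parts:
\begin{align*}
E=\tfrac12\int q(H)+\int\chi\,(\tr H+h_\mu(j))+\int(1-\chi)h^\circ_\mu(j)+\int\chi'\,v_1\D_1v_2.
\end{align*}
The last term is weakly continuous. By Poincar\'e's inequality in $x_1$, its modulus is at most $(P/L)\|H\|^2_{L^2}$. Taking for $L$ a large multiple of $P$ gives all the assertions.
\end{proof}

\begin{defn}
We let $\mu_c$ be the infimum of the $\mu$ for which $E_\mu\geq0$ on $\cA_P$.
\end{defn}

By scaling, $\mu_c$ does not depend on $P<\infty$. Since $\cW_1\geq0$, we have $\mu_c\leq1$. The next lemma will transfer this threshold to the class $\cA$. Its proof is a variant of the Alexander trick.

\begin{lem}\label{approx}
For each $z\in\cA$ there are $z_R\in\cA_0$ with $E(z_R)\to E(z)$ as $R\to\infty$. Consequently, if $E_\mu\geq0$ on the periodic classes, then $E_\mu\geq0$ on $\cA$.
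\end{lem}

\begin{proof}
Let $\phi$ be smooth, with $\phi'>0$, $\phi(t)=t$ for $t\leq1$, and $\phi(t)=3-1/t$ for $t\geq2$. Then $\Phi(x)=R\phi(|x|/R)x/|x|$ is a diffeomorphism of $\R^2$ onto $B_{3R}$. Subtract from $v$ its mean over $\Omega\cap\{R<|x|<2R\}$. For large $R$ we then have $|v(x)|\leq\frac14\max(|x|,R/2)$.

Put $z_R=\Phi\circ z\circ\Phi^{-1}$ in $\Omega\cap B_{3R}$ and $z_R=\id$ elsewhere. This map is continuous across $\D B_{3R}$ because $v=o(|x|)$, and it equals $z$ on $B_{R/2}$. It sends $\Omega\cap B_{3R}$ into $B_{3R}$, so \eqref{CN} is preserved. We have
\begin{align*}
(\nabla z_R-I)\circ\Phi=\big(\nabla\Phi(z)H+\nabla\Phi(z)-\nabla\Phi(x)\big)(\nabla\Phi)^{-1}.
\end{align*}
For $t=|x|/R\geq1/4$,
\begin{align*}
|\nabla\Phi|+|x||\nabla^2\Phi|\leq C/t,\qquad|(\nabla\Phi)^{-1}|^2\det\nabla\Phi\leq Ct.
\end{align*}
Therefore, by Hardy's inequality,
\begin{align*}
\int_{|x|>R/2}|\nabla z_R-I|^2\leq C\int_{|x|>R/2}\frac R{|x|}\Big(|H|^2+\frac{|v|^2}{|x|^2}\Big)\leq C\int_{|x|>R/2}|H|^2\to0.
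\end{align*}
By \eqref{bounds}, $E(z_R)\to E(z)$. Finally, $z_R-\id$ can be repeated with any period $P>6R$ without violating \eqref{CN}.
\end{proof}

\subsection{Linear boundary layers and the Biot threshold}\label{linear}

We recall the standard description of the strongly elliptic system $\dv(A\nabla u)=0$ in a half-plane; see for example \cite{MS}. At frequency $\xi$ in $x_1$, the operator factors as
\begin{align}\label{factor}
A^{22}(\D_2-\xi M')(\D_2+\xi M).
\end{align}
Here $A^{22}$ is positive definite. The matrices $M$ and $M'$ depend only on the sign of $\xi$, and for $\xi\neq0$ the spectra of $\xi M$ and $\xi M'$ lie in the open right half-plane. Since the system is real, $M(-\xi)=-\overline{M(\xi)}$. The decaying solutions are $e^{i\xi x_1}e^{-x_2\xi M}f$, $f\in\C^2$. We write $\cP(t)$ for the Fourier multiplier $e^{-t\xi M}$. The operators $t^l\D_t^l\cP(t)$ and $t^l\D_1^l\cP(t)$ are bounded on $L^2$, uniformly in $t>0$.

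The value of the Hermitian form $\ba$ on such a mode, per unit length, is $|\xi|\,K_\pm f\cdot\bar f$. Here $\pm$ is the sign of $\xi$, and $K_-=\overline{K_+}$ is Hermitian and continuous in $\mu$. On fields with zero trace the determinant in \eqref{a} integrates to zero, so $\ba$ is coercive there. Hence $\ba$ is coercive on $\Omega$ if and only if $K_+>0$. In that case it is also coercive on $\Omega_P$, uniformly in $P$. This holds at $\mu=1$, where the integrand of \eqref{a} is a positive definite form in $H+H^T$.

\begin{prop}\label{gap}
We have $1/4<\mu_B<\mu_c$.
\end{prop}

\begin{proof}
For $v=(\phi'(x_2)\cos x_1,\phi(x_2)\sin x_1)$ with $\phi(s)=(1+2s)e^{-s}$, integration over one period gives $\ba(v,v)=\pi(\frac12(1+\mu^2)+5\mu-2)$. This is negative for $\mu\leq0.29$, so $\mu_B>1/4$.

At $\mu=\mu_B$ the matrix $K_+$ is therefore singular. Thus there is a nonzero decaying mode $u^1=e^{ix_1}V(x_2)$ with $\ba(u^1,\cdot)=0$. By the reflection symmetry in $x_1$, the profile $(-\overline{V_1},\overline{V_2})$ has the same property. So we may take $V_1$ imaginary and $V_2$ real. Also $V_1(0)\neq0$, since otherwise the determinant would integrate to zero.

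Write $\nabla u^1=e^{ix_1}\Xi(x_2)$. The diagonal of $\Xi$ is real and its other entries are imaginary. The natural boundary condition includes $(\Gamma-1)\Xi_{11}(0)+(1+\Gamma)\Xi_{22}(0)=0$. Hence $\Re\Xi(0)$ is a nonzero multiple of $\bB$.

Suppose that $E\geq0$ on $\cA_{2\pi}$. The fields $u^n(x)=u^1(nx)/n$ all lie in the kernel of $\ba$, and small real combinations of their real and imaginary parts give admissible maps. So the cubic term of $E$ vanishes on their span. By polarization,
\begin{align*}
\int\cW'''(I)[\nabla u^1,\nabla u^n,\overline{\nabla u^{n+1}}]=0.
\end{align*}
We substitute $s=nx_2$, multiply by $n$, let $n\to\infty$ and take real parts. This gives $\int_0^\infty\cW'''(I)[\bB,\Xi,\overline\Xi]\,ds=0$, that is, $\int\cW'''(I)[\bB,H,H]=0$ for $v=\Re u^1$.

The quadratic part of the left side of \eqref{virial} is $\frac12\cW'''(I)[\bB,H,H]+AH:\bB H$. Its integral is zero for this $v$, because $\ba(v,\bB v)=0$. The quadratic part of the right side has integral at least $2\Gamma\mu^2\int H_{11}^2>0$, because $\ba(v,v)=0$ and $r\geq0$. This contradiction shows that $E_{\mu_B}$ takes a negative value. By continuity, so does $E_\mu$ for $\mu$ slightly larger.
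\end{proof}

By \eqref{mono} and Lemma \ref{approx},
\begin{align}\label{pos}
E_{\mu_c}\geq0\quad\text{on }\cA_P\text{ for all }P\leq\infty.
\end{align}

\subsection{Regularity and decay of minimizers}

In Sections 2.3 to 2.5, $\mu$ lies in a fixed compact subset of $(\mu_B,1]$, so that $\ba$ is uniformly coercive.

\begin{defn}
A \emph{normalized minimizer} is a minimizer of $E$ on $\cA_P$ with $\|H\|_{L^2(\Omega_P)}=1$, where $P_0\leq P\leq\infty$ and $P_0$ is a large constant.
\end{defn}

\begin{lem}\label{cont}
Normalized minimizers have a common modulus of continuity on $\overline\Omega$. For concentric discs $B_r\subset B_R\subset\Omega$ with $2R<P$,
\begin{align}\label{osc}
(\osc_{B_r}z)^2\log(R/r)\leq C\int_{B_R}|Z|^2.
\end{align}
\end{lem}

\begin{proof}
Let $B\Subset\Omega$ be a disc of diameter less than $P$ on whose boundary $z$ is continuous. Let $\Pi$ be the projection onto the smallest closed axis-parallel rectangle containing $z(\D B)$. The maps $z$ and $\Pi\circ z$ have the same trace. Hence $\int_B\varphi(z)j=0$ for $\varphi$ supported outside the rectangle, and so the two maps have the same Jacobian almost everywhere. The projection strictly lowers $\int_Bq(\nabla z)$ unless it leaves $z$ unchanged. By minimality, $z(B)$ lies in the rectangle. Bounding the oscillation on each circle by the integral of $|Z|$ over it, and integrating in the radius, gives \eqref{osc}.

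Now center the discs on $\D\Omega$, and let $r\leq1$. There is an orientation-preserving bi-Lipschitz map $\psi$ of $\Omega$ onto $\Omega\setminus\overline{B}_{r/2}$ that is the identity outside $B_r$, with constants independent of $r$. Comparing $z$ with $z\circ\psi$ and using \eqref{bounds}, we find
\begin{align*}
\int_{\Omega\cap B_{r/2}}|Z|^2\leq C\int_{\Omega\cap B_r\setminus B_{r/2}}|Z|^2+Cr^2.
\end{align*}
Widman's hole-filling iteration gives $\int_{\Omega\cap B_r}|Z|^2\leq Cr^{2\alpha}$ for some $\alpha>0$. By \eqref{osc}, the oscillation on a Whitney disc at depth $r$ is at most $Cr^\alpha$. Summing along chains of such discs gives $\osc_{\Omega\cap B_r}z\leq Cr^\alpha$. Together with \eqref{osc} this proves the lemma.
\end{proof}

The next lemma follows the blow-up method of partial regularity theory \cite{EG} and uses Lipschitz truncation \cite{AF}. The only additional work is to keep the Jacobian of the comparison map nonnegative.

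\begin{lem}\label{epsreg}
There is $\eps_0>0$ with the following property. Let $z$ be a normalized minimizer, $B_r\subset\Omega$, $2r<P$ and $\|H\|_{L^2(B_r)}\leq\eps_0r$. Then $z$ is a smooth solution of $\dv\cW'(Z)=0$ in $B_{r/2}$, and
\begin{align}\label{interior}
\sup_{B_{r/2}}|\nabla^lH|\leq C_l\,r^{-l-1}\|H\|_{L^2(B_r)},\qquad l\geq0.
\end{align}
\end{lem}

\begin{proof}
Consider rescaled minimizers $z_n=F_nx+\delta_nu_n$ on $B_1$. Assume that $\mu_n$ converges, $F_n\to F$ with $F$ close to $I$, $\delta_n\to0$, $\int u_n=0$, $\|\nabla u_n\|_{L^2}=1$ and $u_n\rightharpoonup u$ in $H^1$. It suffices to show that $\dv(\cW''(F)\nabla u)=0$ and that $\nabla u_n\to\nabla u$ in $L^2(B_{1/2})$. The usual decay of the excess then gives a $C^{1,\alpha}$ estimate. In particular $j>0$, so the constraints are inactive, and Schauder theory gives \eqref{interior}.

Inner variations give $\dv T(\nabla z_n)=0$, where $T(Z)=Z^T\cW'(Z)-\cW(Z)I$ is smooth and grows at most quadratically. Dividing by $\delta_n$, we obtain $\dv(T'(F)\nabla u)=0$ in the limit. The left side equals $F^T\dv(\cW''(F)\nabla u)$. So $u$ solves the linear system and is smooth.

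\textbf{Truncation.} Dropping the index $n$, write $\zeta=F_n^{-1}z_n=x+\xi$, so that $\|\xi\|_{H^1}\leq C\delta$. Fix a small $\eta>0$. Let $\cB$ be the set where the maximal function of $1_{B_1}|\nabla\xi|^2$ exceeds $\eta^2$, and let $d$ be the distance to its complement. Then $|\cB|\leq C\delta^2/\eta^2$ and $d\leq C\delta/\eta$. There is a $C\eta$-Lipschitz map $\xi^L$ equal to $\xi$ on $B_{15/16}\setminus\cB$. We claim that
\begin{align}\label{trunc}
|\xi-\xi^L|\leq\eta'd\quad\text{on }B_{7/8},\qquad\eta'=C\eta\log(1/\eta).
\end{align}
Let $x\in\cB$, and let $x'$ be a nearest point of the complement. Then $\|\nabla\xi\|_{L^2(B_{2d}(x'))}\leq C\eta d$. Poincar\'e's inequality on dyadic discs shows that $\xi(x')$ is within $C\eta d\log(1/\eta)$ of the mean of $\xi$ on $B_{\eta d}(x)$. By \eqref{osc}, the oscillation of $\xi$ on that disc is at most $C\eta d$. This proves \eqref{trunc}. It also follows that $\xi\to0$ uniformly on $B_{7/8}$.

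\textbf{Gluing.} We may assume that $|\nabla u_n|^2dx$ converges weakly to a measure $\nu$. Choose $\rho\in(1/2,3/4)$ with $\nu(\D B_\rho)=0$, and let $S_\sigma=\{||x|-\rho|<\sigma\}$ for small $\sigma$. Put $\zeta^+=e^{C_1\eta'd}(x+\xi^L)$. This map equals $\zeta$ off $\cB$, and $|\nabla\zeta^+-I|\leq C\eta'$. Identifying $\R^2$ with $\C$, define on $S_\sigma$
\begin{align*}
a=a_1+ia_2=\log(\zeta/\rho),\qquad b=b_1+ib_2=\log(\zeta^+/\rho),
\end{align*}
with the same local branch. For a large absolute constant $C_1$, \eqref{trunc} gives $|b_2-a_2|\leq b_1-a_1$. Writing $\med$ for the median of three numbers, set
\begin{align*}
f_1=\med(a_1,0,b_1),\qquad f_2=\med\big(a_2-(f_1-a_1),\,b_2,\,a_2+(f_1-a_1)\big),\qquad\tilde\zeta=\rho e^{f_1+if_2}.
\end{align*}
The map $\tilde\zeta$ does not depend on the branch. It equals $\zeta$ where $a_1\geq0$ and $\zeta^+$ where $b_1\leq0$. Elsewhere it takes its values in the circle $\D B_\rho$. Hence $\det\nabla\tilde\zeta\geq0$. Also $\tilde\zeta=\zeta$ off $\cB$, so $|\nabla\tilde\zeta-I|\leq C(|\nabla\xi|+1_\cB)$.

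For large $n$ we have $\tilde\zeta=\zeta$ where $|x|\geq\rho+\sigma/2$, and $\tilde\zeta=\zeta^+$ where $|x|\leq\rho-\sigma/2$. In $\{\rho-\sigma<|x|<\rho-\sigma/2\}$ we pass from $\zeta^+$ to $x+\delta F_n^{-1}u$ by a fixed cutoff. Both maps have gradients close to $I$. Their difference tends to zero uniformly and is $o(\delta)$ in $L^2$. So the Jacobian stays positive.

After multiplication by $F_n$ we have a competitor $\tilde z_n$. It equals $z_n$ outside $B_{\rho+\sigma}$ and $F_nx+\delta_nu$ in $B_{\rho-\sigma}$. Only discs of radius $O(\delta)$ contribute to $\cB$, so $|\cB\cap S_\sigma|\leq C\int_{S_{2\sigma}}|\nabla\xi|^2$. Therefore
\begin{align}\label{annulus}
\limsup\delta_n^{-2}\int_{S_\sigma}|\nabla\tilde z_n-F_n|^2\leq C\nu(\overline S_{2\sigma}).
\end{align}

\textbf{Comparison.} Up to a null Lagrangian, $\cW(F_n+G)$ equals $\frac12q(G)+\Delta_n(G)$. Here $\Delta_n(G)$ is the value at $\det(F_n+G)$ of $h_\mu$ minus its tangent at $\det F_n$, and $0\leq\Delta_n(G)\leq C|G|^2$. Minimality and \eqref{annulus} give, on letting $\sigma\to0$,
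\begin{align*}
\limsup\int_{B_\rho}\tfrac12q(\nabla u_n)+\delta_n^{-2}\Delta_n(\delta_n\nabla u_n)\leq\int_{B_\rho}\tfrac12q(\nabla u)+\tfrac12h_\mu''(\det F)(\cof F:\nabla u)^2.
\end{align*}
Taylor expansion on $\{|\nabla u_n|\leq\delta_n^{-1/4}\}$ shows that the lower limit of the second integral on the left is at least the second integral on the right. Hence $\int_{B_\rho}q(\nabla u_n)\to\int_{B_\rho}q(\nabla u)$, which is the required strong convergence.
\end{proof}

By Lemma \ref{epsreg}, normalized minimizers are smooth, with $H$ small, below a fixed depth $L_0$. There they are classical solutions of a small perturbation of a linear elliptic system. So \eqref{interior} holds for all discs in $\{x_2>L_0\}$, whatever their radius. We set
\begin{align}
m(L)=\int_{\Omega_P\cap\{x_2>L\}}|H|^2,\qquad\theta=\sup_x\int_{\Omega\cap B_1(x)}|H|^2,\qquad k=2\pi/P.
\end{align}

\begin{prop}\label{decay}
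(i) Normalized minimizers satisfy $m(L)\leq CL^{-2}e^{-ckL}$ for all $L>0$. After subtraction of a constant, $v\to0$ as $x_2\to\infty$, and $\|v\|_{L^\infty}\leq C$.

(ii) For each fixed $L>0$, $m(L)\to0$ as $\theta\to0$.
\end{prop}

\begin{proof}
Extend $v$ evenly across $\D\Omega$. Let $v^\sharp$ be its mollification at a fixed scale, so large that $|\nabla v^\sharp|\leq1/2$. Then $\Theta=(\id+v^\sharp)^{-1}$ is a diffeomorphism, and $|\Theta(z(x))-x|\leq2|v-v^\sharp|(x)\leq C_0$ by Lemma \ref{cont}. By Poincar\'e's inequality, the function $\omega=|H|^2+|\nabla v^\sharp|^2+|v-v^\sharp|^2$ has integral at most $C$ over $\Omega_P$, and at most $C\theta$ over any unit disc.

Let $\nabla\varphi\in H^3(\Omega_P)$, and extend $\varphi$ across the boundary by a higher order reflection. Put $\varphi^*(x)=\sup_{B_{C_0}(x)}(|\nabla\varphi|+|\nabla^2\varphi|)$ and $\psi=\varphi\circ\Theta$. The variation $(\id+t\psi)\circ z$ gives $\int\Sigma:\nabla\psi(z)=0$. Since
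\begin{align*}
|\nabla\psi(z)-\nabla\varphi|\leq C(|\nabla v^\sharp|+|v-v^\sharp|)\varphi^*,
\end{align*}
we obtain from \eqref{bounds}
\begin{align}\label{weak}
|\ba(v,\varphi)|\leq C\int\omega\varphi^*\leq C\min\big(\|\varphi^*\|_{L^\infty},\ \theta^{1/2}\|\nabla\varphi\|_{H^3}\big).
\end{align}
The last bound uses Sobolev's inequality on unit squares, followed by the Cauchy--Schwarz inequality.

Let $\chi(x_2)$ be a standard cutoff vanishing for $x_2\leq L/2$ and equal to $1$ for $x_2\geq L$. Let $\varphi$ solve the Neumann problem $\ba(\varphi,\cdot)=\int\chi H:\nabla(\cdot)$, so that $m(L)\leq\ba(v,\varphi)$. Coercivity, differentiation in $x_1$ and the equation give $\|\nabla^{l+1}\varphi\|_{L^2}\leq C\|\nabla^l(\chi H)\|_{L^2}$. By \eqref{interior},
\begin{align*}
\|\nabla^{l+1}\varphi\|_{L^2}\leq CL^{-l}m(L/4)^{1/2},\qquad l\leq3,
\end{align*}
provided either $L\geq4L_0$, or $\theta$ is small in terms of $L$. In the second case \eqref{weak} gives $m(L)\leq C_L\theta^{1/2}$, which proves (ii).

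For $4L_0\leq L\leq P$, Sobolev's inequality at scale $L$ and \eqref{weak} give $m(L)\leq CL^{-1}m(L/4)^{1/2}$. Since $m\leq1$, iteration yields $m(L)\leq CL^{-2}$ for $L\leq P$.

If $P<\infty$ and $L>L_0$, the horizontal mean of $\cW'(Z)e_2$ is independent of the depth, hence zero. Coercivity on $\{x_2>L\}$, the smallness of $H$ there, and Poincar\'e's inequality in $x_1$ give
\begin{align*}
c\,m(L)\leq\int_{x_2>L}\cW'(Z):H=-\int_{x_2=L}\cW'(Z)e_2\cdot v\leq-CP\,m'(L).
\end{align*}
This supplies the exponential factor. By \eqref{interior}, $|H|\leq Cx_2^{-2}$ at large depth. The remaining assertions follow by vertical integration and Lemma \ref{cont}.
\end{proof}

\subsection{The far field of a diffuse sequence and its corrector}

\begin{defn}
A sequence of normalized minimizers with finite periods is \emph{diffuse} if $\mu\to\mu_c$, $P\to\infty$ and $\theta\to0$ along it.
\end{defn}

In this section and the next we fix a diffuse sequence, omit its index, and normalize $v$ as in Proposition \ref{decay}(i). The letter $\eps$ denotes any quantity that tends to zero along the sequence. We write $\|f(s)\|_2$ for the $L^2$ norm on the circle $\{x_2=s\}$, and $\|f(s)\|$ for the sum of the $L^2$ and $L^\infty$ norms there. We use the weights
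\begin{align*}
\varrho_a(s)=(1+s)^{-a}e^{-cks}.
\end{align*}
A factor $k(1+s)$ can always be absorbed into $\varrho_a$ by decreasing $c$.

\begin{lem}\label{far}
We have
\begin{gather}
\|\nabla^lv(s)\|\leq\eps\varrho_{l+1/4}(s)\quad\text{for }s\geq1,\ l\geq0,\label{deep}\\
\|v\|_{L^\infty}+\int_{x_2<1}|v|^2+x_2^2|H|^2\leq\eps.\label{layer}
\end{gather}
Moreover $v=u+g$, where $u(\cdot,s)=\cP(s+1)f$ for a real function $f$ of mean zero, and
\begin{align}\label{ug}
\|\nabla^lu(s)\|\leq\eps\varrho_{l+1/4}(s)\quad(s\geq-\tfrac78),\qquad\|g(s)\|_2+s\|\nabla g(s)\|_2\leq\eps\varrho_{7/8}(s)\quad(s\geq1).
\end{align}
\end{lem}

\begin{proof}
Interpolating between the two parts of Proposition \ref{decay} gives $m(s)^{1/2}\leq\eps\varrho_{3/4}(s)$ for $s\geq1/2$. Squaring \eqref{interior} and integrating in $x_1$ gives $\|\nabla^lH(s)\|_2\leq Cs^{-l-1/2}m(s/2)^{1/2}$. Sobolev's inequality on the circle and vertical integration yield \eqref{deep}.

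Next, $\int_{x_2<1}x_2^2|H|^2\leq\delta^2+m(\delta)$ for every $\delta>0$, so this integral tends to zero. By Hardy's inequality and \eqref{deep}, so does $\int_{x_2<1}|v|^2$. Equicontinuity then gives \eqref{layer}.

Let $R=(\D_2+\xi M)v$, with $\xi M$ acting as a Fourier multiplier. For $s\geq1$, the equation gives $\|\dv(AH)(s)\|_2\leq C\|H(s)\|\,\|\nabla H(s)\|\leq\eps\varrho_{7/2}$. We invert the first factor of \eqref{factor} by integrating from $s=\infty$, and get $\|R(s)\|_2\leq\eps\varrho_{5/2}$. Also
\begin{align*}
v(s)=\cP(s-1)v(1)+\int_1^s\cP(s-t)R(t)\,dt.
\end{align*}
Put $f=v(1)+\int_1^\infty R(t)\,dt$. Its mean is the limit of $v$ at infinite depth, which is zero. For $1\leq t\leq s$ the operator $\cP(s+1)-\cP(s-t)$ has norm at most $Ct/s$. Hence $\|g(s)\|_2\leq\eps/s$.

With \eqref{deep} this gives $\|\cP(t)f\|_2\leq\eps(1+t)^{-1/4}$ for $t\geq0$. The bounds on $u$ follow from the semigroup property, since all frequencies of $f$ satisfy $|\xi|\geq k$. Finally, we interpolate between $\|g(s)\|_2\leq\eps/s$ and $\|\D_1^lg(s)\|_2\leq\eps\varrho_{l+1/4}$, for $l=0$ and $l=6$, with exponents $5/6$ and $1/6$. This bounds $g$ and $\D_1g$ as claimed. The relation $\D_2g=-\xi Mg+R$ bounds $\D_2g$.
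\end{proof}

\textbf{The conformal field.} Let $N=e_2\otimes e_1$ and
\begin{align}\label{X}
b=e^{ikx_1},\qquad X=b\Big(\frac1{ik},x_2\Big),\qquad\nabla X=b\,(I+ikx_2N).
\end{align}
If $X^r$ is the real or the imaginary part of $X$, then $\Phi_t=\id+tX^r$ is a diffeomorphism of $\R^2$ for $|t|<1$. It preserves $\Omega$ and commutes with translation by $P$.

We will use the following formula twice. For a smooth function $\mathcal F$ and real $2\times2$ matrices $Y,U,Q$,
\begin{multline}\label{second}
\frac{d^2}{dt^2}\Big|_{t=0}\mathcal F\big(Y+tU(I+tQ)^{-1}\big)\det(I+tQ)\\
=\mathcal F''[U,U]+2\mathcal F':U\big((\tr Q)I-Q\big)+2\mathcal F\det Q.
\end{multline}
We will add the results for the real and imaginary parts of a complex variation. For this we note that
\begin{align}\label{sum}
\det\Re\nabla X+\det\Im\nabla X=1,\qquad(\tr\overline{\nabla X})I-\overline{\nabla X}=\bar b\,(I+ikx_2N).
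\end{align}

For a real field $v$ and a complex field $w$, put $G=k^{-1}\bar b\,\nabla w$ and
\begin{gather}
D^0=i(v_1I+v_2N)-kx_2v_1N+G,\qquad U^0=D^0+ix_2[N,\nabla v],\notag\\
\cR(v,w)=\int AU^0:\overline{U^0}+\frac2kA\nabla v:\Re D^0-2x_2\,A\nabla v:(\Im U^0)N.\label{R}
\end{gather}
This quadratic form has the following meaning. Define $v_t$ by $v_t\circ\Phi_t=v+t((\nabla X^r)v+w^r)$, where $w^r$ is the corresponding part of $w$. Then
\begin{align*}
\nabla v_t\circ\Phi_t=\nabla v+t\,(kbU^0)^r(I+t\nabla X^r)^{-1}.
\end{align*}
So \eqref{second} and \eqref{sum} give, for smooth $v$ and $w$ such that $v$ and $\nabla w$ decay exponentially with their derivatives,
\begin{align}\label{Rmeaning}
\sum_{\Re,\Im}\frac{d^2}{dt^2}\Big|_{t=0}\tfrac12\ba(v_t,v_t)=\ba(v,v)+k^2\cR(v,w).
\end{align}

\begin{lem}\label{mobius}
Let $u$ be as in Lemma \ref{far}. There is a smooth periodic field $w_0$ on $\{x_2\geq-1/2\}$, equal to a constant plus an exponentially decaying field, such that $\cR(u,w_0)=0$. The matrix $G_0=k^{-1}\bar b\,\nabla w_0$ has horizontal mean zero, and for $l=0,1$,
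\begin{align}\label{G0}
\|\nabla^lG_0(s)\|\leq\eps\varrho_{l+1/4}(s),\qquad\|\nabla^l\Re G_0(s)\|\leq\eps k\,\varrho_{l-3/4}(s).
\end{align}
\end{lem}

\begin{proof}
Write $u=\sum_{n\neq0}e^{inkx_1}e^{-nkx_2M}f_n$, with $M=M(nk)$ in the $n$th term. Define
\begin{align}\label{zeta}
\zeta=\sum_{n\neq0}(1-n)e^{i(n+1)kx_1}e^{-(n+1)kx_2M}f_n,\qquad w_0=\zeta-(\nabla X)u+(\nabla u)X.
\end{align}
For $n\neq0$, the integer $n+1$ is zero or has the sign of $n$. Hence $\zeta$ solves $\dv(A\nabla\zeta)=0$, and each of its terms is either constant or decaying. On the boundary $\nabla X=bI$, so $w_0=0$ there. The field $\bar bw_0$ contains only nonzero frequencies, and so does $G_0$.

\textbf{The identity.} For the family $u_t$ in \eqref{Rmeaning}, the first derivative $\dot u$ at $t=0$ is the real or imaginary part of $\zeta$. So the left side of \eqref{Rmeaning} is $\ba(\zeta,\bar\zeta)+\ba(u,\sum\ddot u)$. The second term depends only on the trace of $\sum\ddot u$, because $u$ solves the linear system.

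On the boundary, $u_t(x_1+tX_1^r)=(1+t\D_1X_1^r)u(x_1)$. The $n$th Fourier coefficient of this trace is
\begin{align*}
\frac1P\int_0^Pu(x_1,0)\,(1+t\D_1X_1^r)^2e^{-ink(x_1+tX_1^r)}\,dx_1.
\end{align*}
We differentiate twice and add the results for $X_1^r=k^{-1}\sin kx_1$ and $X_1^r=-k^{-1}\cos kx_1$. This gives $(2-n^2)f_n$. With $\kappa_n=2\pi K_\pm f_n\cdot\bar f_n$, we conclude that
\begin{align*}
k^2\cR(u,w_0)=\sum_{n\neq0}\big((1-n)^2|n+1|+(2-n^2)|n|-|n|\big)\kappa_n.
\end{align*}
Since $u$ is real, $\kappa_{-n}=\kappa_n$. For $n\geq1$, the coefficients of $\kappa_n$ and $\kappa_{-n}$ add up to $2n(n^2-1)+2n(1-n^2)=0$.

\textbf{The estimates.} At depth $s$, the field $k^{-1}\bar bw_0$ is obtained from $u(s)$ by the multiplier
\begin{align*}
-sM-isN+(k-\xi)s^2M^2\phi(ksM),\qquad\phi(t)=(e^{-t}-1+t)/t^2.
\end{align*}
Then $G_0$ is obtained by applying $(\D_1+ik,\D_2)$. For $k(1+s)\leq1$, the first bound in \eqref{G0} follows from \eqref{ug}. If $k$ is set equal to zero in these two operators, the result is purely imaginary, because $M(-\xi)=-\overline{M(\xi)}$. The remaining terms carry an additional factor $O(k(1+s))$. This gives the second bound.

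For $k(1+s)\geq1$ the second bound follows from the first. To prove the first, we estimate the three terms of $w_0$ in \eqref{zeta} separately, using $k^{-1}\leq1+s$. The last two are covered by \eqref{ug}. In $\nabla\zeta$ the term $n=-1$ is absent, and $|n+1|\geq|n|/2$ in all other terms. Therefore $k^{-1}\bar b\,\nabla\zeta(s)$ is obtained from $\cP((1+s)/4)f$ by a multiplier of size at most $C(1+s)^2\xi^2e^{-c(1+s)|\xi|}$, where $|\xi|\geq k$. Each further derivative costs a factor $C|\xi|$. This proves the $L^2$ bounds. In both ranges of $s$, the $L^\infty$ bounds follow by applying $\D_1$ once more.
\end{proof}

\subsection{The second variation}\label{secvar}

\begin{prop}\label{nodiffuse}
There is no diffuse sequence.
\end{prop}

\begin{proof}
Suppose there is one. Minimality gives $E(z)\leq0$, while \eqref{mono} and \eqref{pos} give $E(z)\geq-C|\mu-\mu_c|$. Thus $E(z)\to0$. By the second form of \eqref{cW},
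\begin{align}\label{lower}
\tfrac12\mu^2\leq\tfrac12\int q(H)\leq\int\det H\leq\|\nabla v_1\|_{L^2}.
\end{align}

\textbf{The variation.} Fix $\beta>0$ and a real function $\vartheta\in C_c^\infty(\R)$ with $\vartheta'(0)=1$. The relaxation of the bulk is provided by the long wave
\begin{align*}
w_1=-\beta k\,b\,\big(-i(1+\Gamma)\vartheta'(kx_2),\ (1-\Gamma)\vartheta(kx_2)\big).
\end{align*}
The matrix $G_1=k^{-1}\bar b\,\nabla w_1$ depends only on $x_2$, and
\begin{align}\label{G1}
\Re G_1=-\beta k\,\vartheta'(kx_2)\bB,\qquad\int|G_1|^2\leq C\beta^2,\qquad\|\nabla^lG_1(s)\|\leq\eps\varrho_{l+1/4}(s).
\end{align}
Put $w=w_0+w_1$ and $G=G_0+G_1$. Then $|\nabla\Re G|\leq\eps k\varrho_{1/4}$. Define
\begin{align*}
z_t=\big(\id+t(X^r+w^r)\big)\circ z\circ\Phi_t^{-1}.
\end{align*}
By \eqref{layer}, $z$ takes its values in $\{x_2\geq-1/4\}$. On that set, and for small $t$, the left factor is a translate of $\Phi_t$ composed with a map that is $C^1$-close to the identity. So $z_t\in\cA_P$.

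We have $\nabla z_t\circ\Phi_t=Z+t(kbU)^r(I+t\nabla X^r)^{-1}$, where
\begin{align*}
U=DZ+ix_2[N,H],\qquad D=\frac{e^{ikv_1}-1}k(I+ikx_2N)+e^{ikv_1}\big(iv_2N+G(z)\big).
\end{align*}
The energy $E(z_t)$ can be differentiated twice under the integral sign. At bounded depth this is because $j$ is multiplied by a positive factor smooth in $t$, and $jh_\mu'$ and $j^2h_\mu''$ are bounded. At large depth it follows from the exponential decay.

Let $S$ be the sum of the second derivatives at $t=0$ for the real and imaginary parts. By minimality $S\geq0$. By \eqref{second} and \eqref{sum},
\begin{align}\label{S}
0\leq\frac{S-2E(z)}{k^2}=\int\cW''(Z)[U,\overline U]+\frac2k\,\Sigma:\Re D-2x_2\,\cW'(Z):(\Im U)N.
\end{align}

\textbf{Linearization.} Let $D^0,U^0$ be associated with $(v,w)$ as in \eqref{R}. Then
\begin{align*}
D-D^0=\Big(\frac{e^{ikv_1}-1}k-iv_1\Big)(I+ikx_2N)+(e^{ikv_1}-1)\big(iv_2N+G(z)\big)+G(z)-G(x).
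\end{align*}
Since $|v|\leq\eps\varrho_{1/4}$, it follows that
\begin{align}\label{DD}
|D-D^0|\leq\eps|v|\varrho_{5/4},\qquad|\Re(D-D^0)|\leq\eps k|v|\varrho_{1/4}.
\end{align}

We first compare the first and third terms of \eqref{S} with those of \eqref{R}. In the layer $\{x_2<1\}$ we have $|D|\leq\eps$. By \eqref{layer}, the matrices $D$, $U$ and $U^0$ tend to zero in $L^2$ there. Since $\cof Z:U=j\tr D$, Assumption \ref{ass} gives $|\cW''(Z)[U,\overline U]|\leq C(|U|^2+|D|^2)$. Together with \eqref{bounds}, this shows that the layer contributes $o(1)$ to each of these four terms. For $s\geq1$,
\begin{gather*}
\|U^0(s)\|\leq\eps\varrho_{1/4},\qquad\|(U-U^0)(s)\|\leq\eps\varrho_{3/2},\\
|\cW''(Z)-A|\leq C|H|,\qquad|\cW'(Z)-AH|\leq C|H|^2.
\end{gather*}
By \eqref{deep}, the differences of the corresponding terms have integrals at most $\eps\varrho_{7/4}(s)$ over the circle at depth $s$. This is integrable in $s$.

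For the middle term we use \eqref{DD} and \eqref{G0}:
\begin{align*}
\frac1k|\Sigma:\Re(D-D^0)|+\frac1k|\tau:\Re(D^0-G_1)|\leq\eps|H||v|\varrho_{1/4}+\eps|H|^2(1+x_2)^{3/4}.
\end{align*}
The integral of the right side tends to zero. By \eqref{G1}, we have reduced \eqref{S} to
\begin{align}\label{S2}
0\leq\cR(v,w)-2\beta\int\vartheta'(kx_2)\,\bB:\tau+o(1).
\end{align}

\textbf{Removal of the far field.} We expand the quadratic form $\cR(u+g,w_0+w_1)$. Its terms are of five kinds.

(a) The terms involving only $u$ and $w_0$ add up to zero, by Lemma \ref{mobius}.

(b) The terms pairing $G_1$ with $u$ or $G_0$ vanish, since $u$ and $G_0$ have horizontal mean zero.

(c) The term pairing $G_1$ with itself is at most $C\beta^2$.

(d) The term $\frac2k\int A\nabla g:\Re G_1$ equals $-2\beta\int\vartheta'(kx_2)\,\bB:AH$, again because $u$ has mean zero.

(e) Every other term is bounded by $|g|+(1+x_2)|\nabla g|$ times a second factor. By Lemma \ref{far}, \eqref{G0} and \eqref{G1}, this second factor tends to zero in $L^2(\{x_2<1\})$, and its $L^2$ norm at depth $s\geq1$ is at most $\eps\varrho_{1/4}$. The first factor is bounded in $L^2(\{x_2<1\})$ and satisfies \eqref{ug}. Since $\frac78+\frac14>1$, these terms are $o(1)$.

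As $AH+\tau=\Sigma$, inequality \eqref{S2} becomes
\begin{align}\label{S3}
0\leq C\beta^2-2\beta\int\vartheta'(kx_2)\,\bB:\Sigma+o(1),
\end{align}
with $C$ independent of $\beta$. We now insert \eqref{virial}. The term $c_\mu H_{11}$ integrates to zero in $x_1$. The other terms are $O(|H|^2)$. Since $m(1)\to0$ and $k\to0$, we may replace $\vartheta'(kx_2)$ by $1$ in them. Using $E(z)\to0$, $r\geq0$ and \eqref{lower}, we find that the integral in \eqref{S3} is at least $c_0+o(1)$, with $c_0>0$ independent of $\beta$. So $0\leq C\beta^2-2c_0\beta$, which is false for small $\beta$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main2}]
Minimizers exist by Proposition \ref{exist}. For $\mu<\mu_c$ their energy is negative, so they are nontrivial.

Suppose a nontrivial $z\in\cA_1$ has $E_{\mu_c}(z)=0$. By \eqref{pos}, it is a minimizer in $\cA_n$ for every positive integer $n$. We normalize it by shrinking lengths by the factor $\sqrt n\,\|H\|_{L^2(\Omega_1)}$. The resulting period is of order $\sqrt n$, and $\theta=O(n^{-1/2})$. This contradicts Proposition \ref{nodiffuse}. Hence the minimizers at $\mu_c$ are trivial, and by \eqref{mono} so are those for $\mu>\mu_c$.

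Now let $z_n$ be as in the theorem. By Proposition \ref{exist} the $\ell_n$ are bounded, so $E_{\mu_c}(z_n)\to0$ by \eqref{mono}. By \eqref{lsc}, every weak limit modulo constants is a strong limit and has zero energy. It is therefore trivial, and $\ell_n\to0$.

We rescale by $\ell_n$ and keep the notation $z_n$. These are normalized minimizers with periods $1/\ell_n\to\infty$. By Proposition \ref{nodiffuse}, there are unit discs on which $\int|H_n|^2$ is bounded below. By Proposition \ref{decay}(i) these discs stay at bounded depth. After horizontal translations they stay in a bounded set.

After subtraction of constants, the $v_n$ are bounded and equicontinuous. A subsequence converges locally uniformly, and weakly in $H^1_{loc}(\overline\Omega)$, to some $v$ with $z=x+v\in\cA$. We may also assume that $|H_n|^2dx$ converges locally weakly to a measure $\nu$ on $\overline\Omega$ of mass at most $1$.

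It remains to show that the limit has zero energy and that nothing is lost locally. Let $Y=\chi(|x|/R)x$, repeated periodically, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. Let $c_n$ be the mean of $v_n$ on $T_R=\Omega\cap\{R/2<|x|<3R\}$. The first variation along $(\id+tY)\circ(z_n-c_n)\circ(\id+tY)^{-1}$ gives
\begin{align*}
\int\cW(Z_n)\dv Y+\cW'(Z_n):\Big(\big(\nabla Y(z_n-c_n)-\nabla Y\big)Z_n+[\nabla Y,H_n]\Big)=0.
\end{align*}
The $v_n$ are uniformly bounded, so for large $R$ the second integrand vanishes outside $T_R$. On $T_R$ it is bounded by $C(|H_n|^2+R^{-2}|v_n-c_n|^2)$. Since $\dv Y=2$ on $B_R$, Poincar\'e's inequality gives
\begin{align*}
\int_{\Omega\cap B_R}\cW_{\mu_n}(Z_n)\leq C\int_{T_R}|H_n|^2.
\end{align*}
We pass to the limit using \eqref{mono} and the first form of \eqref{cW}:
\begin{align*}
\int_{\Omega\cap B_R}\cW_{\mu_c}(Z)+c\limsup_{n\to\infty}\int_{\Omega\cap B_R}|H_n-H|^2\leq C\nu(\{|x|\geq R/2\}).
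\end{align*}
Let $R\to\infty$. Since $E_{\mu_c}(z)\geq0$ by \eqref{pos}, we conclude that $E_{\mu_c}(z)=0$ and that the convergence is strong on bounded sets. In particular $z$ is nontrivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from \eqref{pos} and Theorem \ref{main2}. The left side of \eqref{mono} has positive integral for every nontrivial $z\in\cA$, so $E_\mu(z)$ is strictly increasing in $\mu$. This gives the first assertion of (ii). It also shows that a crease has negative energy for $\mu<\mu_c$. Lemma \ref{approx} and dilation then give the second assertion.

We have $\mu_c>\mu_B$ by Proposition \ref{gap}. The density $\cW_1$ is nonnegative and vanishes only on rotations. So $E_1(z)=0$ forces $z$ to be a rigid motion, hence trivial, and $\mu_c<1$.

For (iii), a dilate of any crease is a normalized minimizer with $P=\infty$. By Proposition \ref{decay} and \eqref{interior}, $v$ is bounded and
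\begin{align}\label{dec}
|\nabla^lH|\leq C_lx_2^{-2-l}\qquad\text{for large }x_2.
\end{align}
Suppose that the crease is bi-Lipschitz and of class $C^1(\overline\Omega)$. We return to the deformation $y$, and put $J=\det\nabla y$, $p=p(J)$ and $p_c=1/\mu_c$. Outer variations show that $y$ is a $C^1$ weak solution of a strongly elliptic system with the natural boundary condition. It is therefore smooth in $\Omega$, and
\begin{align}\label{EL}
\Delta y=(\cof\nabla y)\nabla p\ \text{ in }\Omega,\qquad\D_2y=p\,(\cof\nabla y)e_2\ \text{ on }\D\Omega.
\end{align}

\textbf{The boundary.} By \eqref{EL}, at a point $x_0\in\D\Omega$ the matrix $\nabla y$ is a rotation times the traction-free state with stretch ratio $\mu'=1/p$. We apply the argument of \cite{BM}. If $\mu'<\mu_c$, part (ii) gives a continuous non-interpenetrating $\tilde y$ that equals $F_{\mu'}x$ outside a bounded set and has lower energy. Extend $y$ to a $C^1$ diffeomorphism near $x_0$, and replace it there by
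\begin{align*}
y\big(x_0+\delta F_{\mu'}^{-1}\tilde y((x-x_0)/\delta)\big).
\end{align*}
For small $\delta$ this is admissible, because $y$ is bi-Lipschitz. It lowers the energy by $c\delta^2+o(\delta^2)$, which is impossible. Hence $p\leq p_c$ on $\D\Omega$.

\textbf{The interior.} We use a maximum principle of the type found by Bauman, Owen and Phillips \cite{BOP}. The matrix $a=(\cof\nabla y)^T\cof\nabla y+|p'(J)|^{-1}I$ is bounded and uniformly positive. Let $\D,\bar\D$ be the complex derivatives. From \eqref{EL} and $\Delta J=\cof\nabla y:\nabla\Delta y+2\sum_i\det\D_i\nabla y$, we get
\begin{align*}
\dv(a\nabla p)=-2\sum_i\det\D_i\nabla y=4\big(|\bar\D^2y|^2-|\D^2y|^2\big).
\end{align*}
Differentiating $J=|\D y|^2-|\bar\D y|^2$ gives $|\D^2y|\leq\kappa|\bar\D^2y|+C|\nabla p|$, where $\kappa=\sup|\bar\D y|/|\D y|<1$. Thus $\dv(a\nabla p)\geq c|\nabla^2y|^2-C|\nabla p|^2$. For large $\Lambda$, the bounded function $\psi=1-e^{\Lambda(p-p_c)}$ therefore satisfies
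\begin{align*}
\dv(a\nabla\psi)\leq-c|\nabla^2y|^2\ \text{ in }\Omega,\qquad\psi\geq0\ \text{ on }\D\Omega.
\end{align*}
The Phragm\'en--Lindel\"of principle gives $\psi\geq0$. Since $y$ is not affine, the strong maximum principle gives $\psi>0$ in $\Omega$.

\textbf{The behavior at infinity.} By \eqref{dec}, $a$ tends to a diagonal matrix as $x_2\to\infty$. We rescale the axes so that the limiting operator is the Laplacian, and take polar coordinates $(\rho,\alpha)$ with $\alpha$ measured from the $x_2$ axis. In the sector $|\alpha|\leq3\pi/8$, consider
\begin{align*}
\phi=\rho^{-3/2}\big(\cos\tfrac43\alpha+\tfrac1{20}\cos^2\tfrac43\alpha\big).
\end{align*}
This function vanishes on the sides of the sector and satisfies $\Delta\phi\geq c\rho^{-7/2}$. By \eqref{dec}, $\dv(a\nabla\phi)\geq0$ in the sector for large $\rho$. Comparison gives $\psi\geq c\phi$ there. On the other hand, \eqref{dec} gives $\psi=O(\rho^{-2})$ in the sector. This contradiction completes the proof.
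\end{proof}

\end{document}
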